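\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CR}{\mathcal{R}}
\DeclareMathOperator{\twr}{twr}
\DeclareMathOperator{\spn}{span}

\title{Ramsey growth in fixed dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a semialgebraic relation of any arity on $\RR^d$ has Ramsey function at most $\twr_{d+2}(Cn\log n)$. The height $d+2$ is optimal. No bound on the height in terms of $d$ alone was known for $d\geq 2$, and the result answers a question of Eli\'a\v{s}, Matou\v{s}ek, Rold\'an-Pensado and Safernov\'a. We obtain the same bound, again of optimal height, in $p$-adic fields. We also obtain it for a class of formulas in polynomially bounded $o$-minimal expansions of $\RR$ which contains all formulas when $d=1$. This extends a theorem of Chernikov, Starchenko and Thomas. Finally, we show that their theorem can fail in a polynomially bounded theory with no archimedean model.
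\end{abstract}

\maketitle

\section{Introduction}

Let $\CM$ be a first-order structure and let $\varphi(x_1,\dots,x_k;z)$ be a formula with $|x_1|=\dots=|x_k|=d$. We call $k$ the \emph{arity} and $d$ the \emph{dimension} of $\varphi$. Given a parameter $b$, a sequence $(a_i)$ in $M^d$ is \emph{$\varphi(\cdot\,;b)$-indiscernible} if $\varphi(a_{i_1},\dots,a_{i_k};b)$ has the same truth value for all $i_1<\dots<i_k$. As in \cite{CST}, let $R^*_\varphi(n)$ be the least $N$ such that, for every $b$, each sequence of length $N$ has a $\varphi(\cdot\,;b)$-indiscernible subsequence of length $n$. Put $\twr_1(x)=x$ and $\twr_{j+1}(x)=2^{\twr_j(x)}$. Logarithms are to base $2$. All bounds in this section are for large $n$, with positive constants $c,C$ depending on the formula.

Throughout, $F$ is the field $\RR$ or a finite extension of $\QQ_p$. Ramsey's theorem bounds $R^*_\varphi$ by a tower of height $k$, and in $F$ one exponential can be saved.

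\begin{fact}[\cite{CFPSS} for $\RR$, {\cite[Section 6]{CST}} in general]\label{fac:arity}
Every formula of arity $k\geq2$ in the field $F$ satisfies $R^*_\varphi(n)\leq\twr_{k-1}(n^C)$.
\end{fact}

In dimension one the arity has no effect on the height. Bukh and Matou\v{s}ek \cite{BM} discovered this for the real field, and Chernikov, Starchenko and Thomas generalized it as follows.

\begin{fact}[{\cite[Theorems 1.12 and 1.15]{CST}}]\label{fac:one}
Let $\CM$ be a polynomially bounded $o$-minimal expansion of the real field, or a $P$-minimal expansion of a finite extension of $\QQ_p$ with definable Skolem functions. Then every formula of dimension $1$ satisfies $R^*_\varphi(n)\leq\twr_3(Cn)$.
\end{fact}

Each further dimension costs at least one exponential.

\begin{fact}[\cite{CFPSS} for $d=1$, \cite{EMRS} for $d\geq 2$]\label{fac:lower}
For every $d\geq1$, the real field has a formula of dimension $d$ and arity $d+3$ with $R^*_\varphi(n)\geq\twr_{d+2}(cn)$.
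\end{fact}

Bukh and Matou\v{s}ek asked how large semialgebraic Ramsey functions can be in dimension $d$. The authors of \cite{EMRS} asked whether the height is bounded in terms of $d$ alone, and suggested that $d+2$ might be the right value. The question is recorded as open for all $d\geq2$ by Adibelli and Tomon \cite{AT}. The known bounds that do not depend on the arity restrict the degree $D$ of the defining polynomials instead. Jin and Tomon \cite{JT} proved the bound $2^{n^C}$ for $D=1$, and \cite{AT} gives $\twr_{3D^3}(n)$ in general. We answer the question with the optimal height. Put
\[
\theta_1(n)=n,\qquad \theta_d(n)=n\log n\quad\text{for }d\geq2 .
\]

\begin{thm}\label{thm:fields}
Every formula of dimension $d$ in the field $F$, of any arity, satisfies
\[R^*_\varphi(n)\leq\twr_{d+2}\bigl(C\theta_d(n)\bigr).\]
\end{thm}

Since $R^*_\varphi$ is uniform in the parameters, for a semialgebraic relation $C$ depends only on the description complexity. The proof also applies in the $o$-minimal setting of Fact \ref{fac:one}, to the following formulas.

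\begin{defn}\label{def:split}
A formula $\varphi(x_1,\dots,x_k;z)$ in an expansion of the real field is \emph{split} if it is equivalent to a Boolean combination of formulas
\[\psi\bigl(f(x_1,z),\dots,f(x_k,z);z\bigr),\]
where in each of them $f$ is a definable map into some $\RR^{d'}$, and either $\psi$ is semialgebraic or $d'=1$.
\end{defn}

\begin{thm}\label{thm:omin}
In a polynomially bounded $o$-minimal expansion of the real field, every split formula of dimension $d$ satisfies $R^*_\varphi(n)\leq\twr_{d+2}(C\theta_d(n))$.
\end{thm}

Every formula of dimension $1$ is split, so the case $d=1$ is exactly \cite[Theorem 1.12]{CST}. Every semialgebraic formula is split as well. Theorems \ref{thm:fields} and \ref{thm:omin} are proved in Section \ref{sec:main}.

In Section \ref{sec:lower} we carry Fact \ref{fac:lower} over to the $p$-adics. Adding dummy variables to these examples, and using Fact \ref{fac:arity}, we obtain the exact height for every arity $k\geq 4$ and every dimension.

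\begin{cor}
Let $d\geq1$, $k\geq4$ and $t=\min\{k-1,d+2\}$. In the field $F$, every formula of arity $k$ and dimension $d$ satisfies $R^*_\varphi(n)\leq\twr_t(n^C)$, and some such formula satisfies $R^*_\varphi(n)\geq\twr_t(cn)$.
\end{cor}

Here is a geometric application. Let $\mathrm{ES}_k(n)$ be the least $N$ such that any $N$ points in the plane with distinct first coordinates include $n$ points whose $k$th divided differences are all nonnegative or all nonpositive. Eli\'a\v{s} and Matou\v{s}ek \cite{EM} proved that $\mathrm{ES}_k(n)\leq\twr_k(O(n))$ for $k\geq 2$, and asked whether this is the true order. The sign of a divided difference is a semialgebraic relation of dimension $2$, so the answer is negative for all $k\geq5$.

\begin{cor}
For every $k$ we have $\mathrm{ES}_k(n)\leq\twr_4(C_kn\log n)$.
\end{cor}

Our bounds are first-order statements for each $n$, so they pass to elementarily equivalent structures. It is asked in \cite[Problem 1.16]{CST} whether Fact \ref{fac:one} holds for theories with no archimedean model. In Section \ref{sec:counter} we show that in the $o$-minimal case it does not.

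\begin{thm}\label{thm:counter}
There is a polynomially bounded $o$-minimal expansion of a real closed field which has, for every $k\geq3$, a formula of dimension $1$ and arity $k$ with $R^*_\varphi(n)\geq\twr_{k-1}(cn)$.
\end{thm}

We outline the proof of the upper bound. Let $V$ be the space of polynomials of bounded degree in a single point. Suppose we have $u_1,\dots,u_e\in V$ whose orders of magnitude vary independently along the sequence. The main step is a dichotomy, proved in Section \ref{sec:weights}. Either we find one more independent function at the price of one logarithm, or $V$ has, on a large subsequence, a basis whose members behave like distinct monomials in the $u_j$. The first alternative occurs at most $d$ times, by Abhyankar's inequality or its $o$-minimal analog. In the second, $\varphi$ is decided by linear inequalities in the $\log|u_j|$, and these cost one last logarithm (Section \ref{sec:linear}). The use of fast-growing sequences and dominant terms comes from \cite{BM,CST}, and our treatment of linear inequalities refines that of \cite{JT}.

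We do not settle the following two points.

\begin{prob}
Can $n\log n$ be replaced by $n$ for $d\geq2$? Does Theorem \ref{thm:omin} hold for formulas that are not split?
\end{prob}

\section{Preliminaries on lacunary sequences}\label{sec:prelim}

The letters $I,J,L,B$ denote finite linearly ordered sets, and $L<B$ means that all elements of $L$ precede all elements of $B$. A \emph{sequence} on $I$ is a function $\xi\colon I\to\RR$, and we put $\Delta\xi(i,j)=|\xi(j)-\xi(i)|$. A relation is \emph{homogeneous} on $I$ if it has constant truth value on increasing tuples.

Passing from a large set $I$ to a subset of size at least $c|I|$, respectively $|I|^c$, for a constant $c>0$, is a \emph{constant}, respectively \emph{polynomial}, \emph{loss}. To \emph{$s$-thin} $I$ is to discard its first and last $s$ elements and keep every $s$th element of the rest. For fixed $s$ this is a constant loss.

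\begin{fact}[\cite{APPRS}, see {\cite[Fact 1.4]{CST}}]\label{fac:binary}
A binary semialgebraic relation of bounded description complexity can be made homogeneous on a sequence of points by a polynomial loss.
\end{fact}

\begin{defn}
A sequence $\xi$ is \emph{separated} if it is monotone and $\Delta\xi(i,j)\geq1$ for $i\neq j$. A strictly monotone $\xi$ is \emph{expanding} if $\Delta\xi(i,j)\leq\Delta\xi(j,l)$ for all $i<j<l$, and \emph{contracting} if $\Delta\xi(i,j)\geq\Delta\xi(j,l)$ for all $i<j<l$. In either case it is \emph{lacunary}.
\end{defn}

\begin{rem}\label{rem:thin}
These properties pass to subsequences. We also use the following.
\begin{enumerate}
\item After $s$-thinning, a separated sequence has gaps at least $s$, and an expanding sequence satisfies $(2^s-1)\Delta\xi(i,j)\leq\Delta\xi(j,l)$. So if $\xi$ is expanding, $\xi'$ is strictly monotone, and $\Delta\xi'/\Delta\xi$ lies between two positive constants, then $\xi'$ is expanding after thinning. The same holds for contracting sequences.
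\item Let $\xi$ be lacunary on $I$. Put $i^*=\min I$ if $\xi$ is expanding, and $i^*=\max I$ otherwise. Delete the two endpoints of $I$ and define the \emph{profile} $\hat\xi(i)=\Delta\xi(i,i^*)$. Then $\xi=\mathrm{const}\pm\hat\xi$ and $\hat\xi>0$. At each step $\hat\xi$ is at least doubled if $\xi$ is expanding, and at least halved otherwise. When we pass to a subset, we keep the same profile.
\end{enumerate}
\end{rem}

The next lemma is an asymmetric form of \cite[Lemma 4.1]{BM}.

\begin{lem}\label{lem:cups}
A strictly monotone sequence of length at least $\binom{a+b-2}{a-1}$ has an expanding subsequence of length $a$ or a contracting subsequence of length $b$.
\end{lem}
\begin{proof}
We use induction, the cases $a=1$ and $b=1$ being trivial. Cut the sequence at the midpoint of its range. An expanding subsequence of the first part can be extended by the last term of the whole sequence. A contracting subsequence of the second part can be extended by the first term. Now apply Pascal's rule.
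\end{proof}

\begin{defn}\label{def:chain}
Let $\Xi$ be a set of strictly monotone sequences on $I$, and let $Q\geq2$. A \emph{$Q$-shrinking} for $\Xi$ on $I$ assigns to each nonempty $L\subseteq I$ a subset $L^\circ\subseteq L$ with $|L^\circ|\geq|L|/Q$, such that for each $\xi\in\Xi$ that is not contracting on $I$,
\begin{equation}\label{eq:shrink}
\Delta\xi(i,j)\leq\Delta\xi(j,l)\qquad\text{for all }i<j\text{ in }L^\circ\text{ and all }l>L .
\end{equation}
Given a shrinking, nonempty sets $B_1,\dots,B_T\subseteq I$ form a \emph{chain} if there are sets $L_t<B_t$ with $B_{t'}\subseteq L_t^\circ$ for all $t<t'$. A \emph{transversal} consists of one element of each $B_t$.
\end{defn}

In a chain we have $B_1>\dots>B_T$, and \emph{every member of $\Xi$ is lacunary on every transversal}. Moreover,
\begin{equation}\label{eq:halving}
\text{each $J\subseteq I$ with $|J|\geq(3Q)^T$ contains a chain with all $|B_t|\geq|J|/(3Q)^T$.}
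\end{equation}
Indeed, start with $J_1=J$, cut $J_t$ into parts $L_t<B_t$ of size at least $|J_t|/3$, and put $J_{t+1}=L_t^\circ$.

\begin{lem}\label{lem:shrink}
For all $q,c\in\NN$ there is $C$ with the following property. Let $T\geq2$, let $|I|\geq2^{T^C}$, and let $\Xi$ be a set of at most $q$ strictly monotone sequences on $I$. Then there are $Q\geq2$ and $I'\subseteq I$ such that $|I'|\geq Q^{T^c}$ and $\Xi$ has a $Q$-shrinking on $I'$.
\end{lem}
\begin{proof}
First let $\xi$ have no contracting subsequence of length $R$ in a set $L$. Put $\delta(i)=\Delta\xi(i,\max L)$. Partition $L\setminus\{\max L\}$ according to $\lfloor\log\delta(i)\rfloor$, and let $\{\max L\}$ be one more class. If $i<j$ lie in one class and $l>L$, then $\Delta\xi(i,j)=\delta(i)-\delta(j)<\delta(j)\leq\Delta\xi(j,l)$. So each class satisfies \eqref{eq:shrink} for $\xi$. Choosing one point from every second class gives a contracting subsequence. Hence there are at most $2R+1$ classes, and one of them has size at least $|L|/(2R+1)$.

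Put $R_0=2$ and $R_{j+1}=(2R_j+1)^{(q+1)T^c}$. Then $R_{q+1}\leq2^{T^C}$ for a suitable $C$. Start with $I'=I$ and $j=q+1$. As long as some $\xi\in\Xi$ is not contracting on $I'$ but has a contracting subsequence of length $R_{j-1}$ there, replace $I'$ by that subsequence and decrease $j$ by one. This happens at most $q$ times, so we stop with $j\geq1$ and $|I'|\geq R_j$. Applying the first paragraph in turn to each member of $\Xi$ that is not contracting on $I'$, we get a $Q$-shrinking with $Q=(2R_{j-1}+1)^{q+1}$.
\end{proof}

Taking $c=3$ and using \eqref{eq:halving}, we recover a lemma of Jin and Tomon \cite{JT}.

\begin{cor}\label{cor:lacunary}
For every $q$ there is $C$ such that, if $T\geq2$ and $|I|\geq2^{T^C}$, then any $q$ strictly monotone sequences on $I$ are simultaneously lacunary on a subset of size $T$.
\end{cor}

\section{Orders of magnitude in a space of functions}\label{sec:weights}

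In this section $V$ is an $F$-vector space of functions $I\to F$, of dimension at most $m$, which contains the constants. We fix a finite set $W$ of positive real functions on $I$, called \emph{weights}, with $1\in W$. We assume that the ratio of any two distinct weights is monotone, and changes by a factor greater than $16m^2$ from each element of $I$ to the next. We order $W$ by putting $w<w'$ if $w'/w$ is increasing.

\begin{defn}
Let $f\in V$ be nowhere zero on $J\subseteq I$. We say that $f$ \emph{has weight $w$} on $J$ if $|f|/w$ varies by a factor at most $2$ on $J$. We say that $f$ is \emph{free} on $J$ if, for every $w\in W$, the values of $|f|/w$ at any two points of $J$ differ by a factor at least $2$.
\end{defn}

\begin{lem}\label{lem:nocancel}
Let $f_1,\dots,f_r$, with $r\leq m$, have weights $w_1<\dots<w_r$ on $J$. Then $|f_l/f_r|$ is decreasing on $J$ for $l<r$. For any $c_1,\dots,c_r\in F$, the inequality
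\[\Bigl|\sum_l c_lf_l\Bigr|\geq\frac12\max_l|c_lf_l|\]
fails at fewer than $m^2$ points of $J$.
\end{lem}
\begin{proof}
For $l<l'$, the function $|f_l/f_{l'}|$ drops by a factor greater than $4m^2$ at each step. So the ratio of two nonzero terms has absolute value in $[1/(2m),2m]$ at no more than one point. Away from these points, the largest term exceeds each of the others by a factor $2m$.
\end{proof}

\begin{lem}\label{lem:select}
Let $g\in V$, $W'\subseteq W$ and $M>0$. Let $B_1,\dots,B_T$ be disjoint sets of size at least $2|W|TM$. Suppose that each subset of $\bigcup_tB_t$ on which $g$ vanishes, or has a weight in $W'$, has fewer than $M$ elements. Then there is a transversal on which $g$ is nowhere zero and satisfies the condition for freeness for all $w\in W'$.
\end{lem}
\begin{proof}
Choose the points one at a time, avoiding the zeros of $g$. For each $w\in W'$, an earlier point excludes two sets on which $g$ has weight $w$. In total fewer than $M+2|W|(T-1)M$ points are excluded.
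\end{proof}

Now fix $T,Q\geq2$ and a $Q$-shrinking on $I$ for some set of sequences. Assume that
\begin{equation}\tag{$*$}
\text{no $g\in V$ is free on a transversal of a chain of length $T$.}
\end{equation}
Put $K=32(4m+1)$. Choose $A\geq\max\{m^2,2|W|\}$ such that the compact set $\{z\in F:1/4\leq|z|\leq4\}$ is covered by $A$ balls of radius $1/(8K)$ with centers in this set. Define
\[Q_{-1}=1,\qquad P_r=3AQQ_{r-1},\qquad Q_r=2ATP_r^T\qquad(0\leq r\leq m).\]
Then $Q_m\leq Q^{T^c}$, where $c$ depends only on $m$, $|W|$ and $F$.

\begin{prop}\label{prop:key}
Assume $(*)$. Let $0\leq r\leq m$, let $f_1,\dots,f_r\in V$ have weights $w_1<\dots<w_r$ on a nonempty $J\subseteq I$, and let $y\in V$. Then there are $f\in y+\spn(f_1,\dots,f_r)$ and $J'\subseteq J$, with $|J'|\geq|J|/Q_r$, such that on $J'$ the function $f$ vanishes or has a weight outside $\{w_1,\dots,w_r\}$.
\end{prop}
\begin{proof}
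If $|J|\leq Q_r$, a single point will do: for $r\geq1$ we can make $f$ vanish there, and for $r=0$ the function $y$ vanishes or has every weight. So let $|J|>Q_r$. Put $M=|J|/Q_r$ and $Y=y+\spn(f_1,\dots,f_r)$, and suppose that the conclusion fails. That is,
\begin{equation}\label{eq:fail}
\parbox{0.82\textwidth}{every subset of $J$ on which a member of $Y$ vanishes, or has a weight outside $\{w_1,\dots,w_r\}$, has fewer than $M$ elements.}
\end{equation}
We argue by induction on $r$. For $r=0$, take a chain in $J$ as in \eqref{eq:halving}. Lemma \ref{lem:select} with $W'=W$ shows that $y$ is free on a transversal, contradicting $(*)$.

Let $r\geq1$. The $f_l$ are linearly independent by Lemma \ref{lem:nocancel}. For $g\in Y$, let $\kappa(g)$ be the coefficient of $f_r$ in $g-y$. A \emph{tube} is a triple $(g,L,\rho)$ with $g\in Y$, $L\subseteq J$, $\rho\geq0$ and
\[|g|\leq\rho|f_r|\quad\text{on }L.\]
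Its \emph{ball} is the closed ball in $F$ with center $\kappa(g)$ and radius $K\rho$.

Let $(g,L,\rho)$ and $(g',L',\rho')$ be tubes with $|L\cap L'|\geq m^2$. By Lemma \ref{lem:nocancel}, at some point of $L\cap L'$ every term in the expansion of $g-g'$ in the $f_l$ has absolute value at most $2(\rho+\rho')|f_r|$. This remains true at all later points of $J$, since each $|f_l/f_r|$ is nonincreasing. Hence
\begin{align}
|\kappa(g)-\kappa(g')|&\leq2(\rho+\rho'),\label{eq:coef}\\
|g(i)-g'(i)|&\leq2m(\rho+\rho')|f_r(i)|\qquad\text{for all $i\in J$ with $i>L\cap L'$}.\label{eq:right}
\end{align}

\medskip\noindent\emph{Step 1: two tubes with disjoint balls.}
Let $J_*\subseteq J$ have size at least $|J|/P_r^{T-1}$. Consider all tubes $(g,L,\rho)$ with $L\subseteq J_*$ and $|L|\geq|J_*|/(AQ_{r-1})$. We claim that two of them have disjoint balls.

Otherwise all their balls have a common point $\kappa^*$. Indeed, pairwise intersecting balls are compact intervals when $F=\RR$, and are nested compact sets when $F$ is $p$-adic. Apply the induction hypothesis to $J_*$, the functions $f_1,\dots,f_{r-1}$ and $y+\kappa^*f_r$. We get $f\in Y$ with $\kappa(f)=\kappa^*$ and a set $J'\subseteq J_*$ with $|J'|\geq|J_*|/Q_{r-1}\geq M$. By \eqref{eq:fail}, $f$ must have weight $w_r$ on $J'$.

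Thus $|f/f_r|$ varies by a factor at most $4$ on $J'$. Divide $f/f_r$ by one of its values and use the choice of $A$. This gives $b\in F^\times$ and $L\subseteq J'$ with $|L|\geq|J'|/A$, such that $|f/f_r-b|\leq|b|/(2K)$ on $L$. So $(f-bf_r,L,|b|/(2K))$ is one of our tubes. Its ball has center $\kappa^*-b$ and radius $|b|/2$, and does not contain $\kappa^*$. This contradiction proves the claim.

\medskip\noindent\emph{Step 2: a chain.}
Put $J_1=J$. Given $J_t$, apply Step 1 to it. By comparing medians, we can shrink the two sets obtained, each by a factor at most $3$, so that one precedes the other. We get tubes $(g_t,L_t,\rho_t)$ and $(g'_t,B_t,\rho'_t)$ inside $J_t$, with $L_t<B_t$ and
\[\delta_t:=|\kappa(g_t)-\kappa(g'_t)|>K\max\{\rho_t,\rho'_t\}.\]
Put $J_{t+1}=L_t^\circ$, so that $|J_{t+1}|\geq|J_t|/P_r$. After $T$ steps we have a chain $B_1,\dots,B_T$. All the $L_t$ and $B_t$ have size at least $|J|/P_r^T=2ATM>2m^2$.

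Both $L_{t+1}$ and $B_{t+1}$ lie in $L_t$. So \eqref{eq:coef} gives
\[\delta_{t+1}\leq4\rho_t+2\rho_{t+1}+2\rho'_{t+1}\leq4\rho_t+\delta_{t+1}/2 .\]
Hence $\delta_{t+1}\leq8\rho_t$, and therefore $\rho_{t+1}\leq\rho_t$.

\medskip\noindent\emph{Step 3: a free function.}
Let $g=g_T$. For $t<t'$ we have $L_T\subseteq L_t$, $B_{t'}\subseteq L_t$ and $B_{t'}>L_T$. So \eqref{eq:right}, applied to $g$ and $g_t$, gives
\begin{equation}\label{eq:upper}
|g|\leq(4m+1)\rho_t|f_r|\quad\text{on }B_{t'}.
\end{equation}
On the other hand, \eqref{eq:coef} gives $|\kappa(g)-\kappa(g_t)|\leq4\rho_t\leq\delta_t/2$, so $|\kappa(g)-\kappa(g'_t)|\geq\delta_t/2$. By Lemma \ref{lem:nocancel}, $|g-g'_t|\geq\delta_t|f_r|/4$ on a set $B_t^*$ obtained by deleting fewer than $m^2$ points of $B_t$. Therefore
\begin{equation}\label{eq:lowerb}
|g|\geq\delta_t|f_r|/8>4(4m+1)\rho_t|f_r|\quad\text{on }B^*_t .
\end{equation}

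Let $i\in B_t^*$ and $i'\in B^*_{t'}$ with $t<t'$, so that $i'<i$. By \eqref{eq:upper} and \eqref{eq:lowerb}, $|g/f_r|$ is at least four times larger at $i$ than at $i'$. For $w\leq w_r$, the value of $|f_r|/w$ at $i$ is at least half its value at $i'$. So on every transversal of the chain $(B_t^*)$, the condition for freeness holds for all $w\leq w_r$.

Finally, $|B_t^*|\geq ATM$. By \eqref{eq:fail}, Lemma \ref{lem:select} applies with $W'=\{w:w>w_r\}$. It gives a transversal on which $g$ is free, contradicting $(*)$.
\end{proof}

\begin{defn}
Fix at most $m$ \emph{marked} functions in $V$. A set $J\subseteq I$ is \emph{prepared} if the following hold.
\begin{enumerate}
\item The restriction of $V$ to $J$ is spanned by at most $m$ functions which have pairwise distinct weights on $J$.
\item For each marked $\phi$ there is $a\in F$ such that, on $J$, the function $\phi-a$ vanishes or has a weight other than $1$.
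\end{enumerate}
\end{defn}

\begin{cor}\label{cor:prepared}
If $(*)$ holds, there is a prepared $J\subseteq I$ with $|J|\geq|I|/Q^{T^c}$, where $c$ depends only on $m$, $|W|$ and $F$.
\end{cor}
\begin{proof}
Apply Proposition \ref{prop:key} to each member $y$ of a basis of $V$ in turn, taking for $f_1,\dots,f_r$ the nonvanishing functions found so far. Then apply it to each marked function, with $r=1$ and $f_1=1$. This makes at most $2m$ applications.
\end{proof}

\section{Linear inequalities along lacunary sequences}\label{sec:linear}

Part (a) of the next proposition is the semilinear Ramsey theorem of \cite{JT}, together with the lacunarity that its proof provides. Part (b) is the source of the term $n\log n$.

\begin{prop}\label{prop:linear}
For all $k,q$ there is $C$ such that the following holds for $n\geq2$. Let $\Xi$ be a set of at most $q$ strictly monotone sequences on $J$. Consider at most $q$ inequalities
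\[c+\xi_1(i_1)+\dots+\xi_k(i_k)>0,\qquad c\in\RR,\quad\xi_j\in\Xi\cup\{0\}.\]
Assume one of the following.
\begin{enumerate}[(a)]
\item $|J|\geq2^{n^C}$.
\item $|J|\geq n^{Cn}$, and there is a set $\Gamma$ of at most $q$ strictly monotone sequences with two properties. The difference of any two distinct members of $\Gamma$ is lacunary. Each member of $\Xi$ is lacunary or equals $a\gamma$ with $\gamma\in\Gamma$ and $1/q\leq|a|\leq q$.
\item $|J|\geq2^{Cn}$, and all members of $\Xi$ have the form $a\gamma$, with $1/q\leq|a|\leq q$, for a single sequence $\gamma$.
\end{enumerate}
Then $J$ has a subset of size $n$ on which all the inequalities are homogeneous and all members of $\Xi$ are lacunary.
\end{prop}
\begin{proof}
We begin with a criterion.
\begin{equation}\label{eq:criterion}
\parbox{0.82\textwidth}{If all members of $\Xi$ are lacunary, and all comparisons $\hat\xi(i)\leq\hat\xi'(j)$ with $\xi,\xi'\in\Xi$ are homogeneous on pairs $i<j$, then a constant loss makes the inequalities homogeneous.}
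\end{equation}
Indeed, each inequality reads $c'+\sum_j\pm\hat\xi_j(i_j)>0$, where the sum is over the nonzero $\xi_j$. Pass to an interval on which no profile crosses any of the values $|c'|$. The order of the absolute values of the terms is now the same for all increasing tuples. Then $s$-thin, with $2^{s-1}>k$. Any index of a remaining tuple can be moved $s-1$ places either way in the unthinned set without changing this order. So any two terms differ by a factor at least $2^{s-1}$, and the largest term decides the sign. This proves \eqref{eq:criterion}.

By \eqref{eq:criterion} and Fact \ref{fac:binary}, \emph{a polynomial loss suffices when all members of $\Xi$ are lacunary}. Together with Corollary \ref{cor:lacunary}, this proves (a).

For (c), Lemma \ref{lem:cups} makes $\gamma$ lacunary on a set of size $C_1n$, for any prescribed constant $C_1$. All profiles are bounded multiples of $\hat\gamma$. After thinning, their comparisons are homogeneous, and \eqref{eq:criterion} applies.

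We turn to (b), where we may assume $\Gamma\neq\emptyset$. The first two steps are polynomial losses.

\medskip\noindent\emph{Step 1: reduction to one sequence.}
By Fact \ref{fac:binary}, we may assume that $\Delta\gamma'\leq\Delta\gamma''$ and $\Delta\gamma'\leq\Delta(\gamma''-\gamma')$ are homogeneous for all $\gamma',\gamma''\in\Gamma$. Choose $\gamma\in\Gamma$ with $\Delta\gamma$ least. For $\gamma'=\gamma+\beta\in\Gamma$, the triangle inequality gives
\[\tfrac12\max\{\Delta\gamma,\Delta\beta\}\leq\Delta\gamma'\leq2\max\{\Delta\gamma,\Delta\beta\}.\]
If the maximum is $\Delta\beta$, then $\gamma'$ is lacunary after thinning, by Remark \ref{rem:thin}. So we may divide $\Xi$ into \emph{old} sequences, which are lacunary, and \emph{new} sequences $\xi$, which satisfy $1/E\leq\Delta\xi/\Delta\gamma\leq E$ with $E=2q$.

\medskip\noindent\emph{Step 2: the old sequences.}
Fix their profiles and make all comparisons between these homogeneous. Consider an increasing profile and a decreasing profile. Keep a suitable half of $J$ and drop boundedly many points. Then there is $\tau>0$ such that one of the two profiles stays above $E\tau$ and the other stays below $\tau/E$. Make $\Delta\gamma\geq\tau$ homogeneous. Now one of the two profiles is \emph{remote}: its values lie all above, or all below, all the numbers $\Delta\xi(i,j)$ with $\xi$ new and $i\neq j$.

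Do this for every such pair. The old profiles that are not remote are then all increasing or all decreasing. Reversing the order of $J$ if necessary, we assume that they are increasing.

\medskip\noindent\emph{Step 3: the new sequences.}
Let $C_1$ be a large constant. We have $\binom{n^{C_1}+C_1n}{C_1n}\leq n^{C_2n}$ for a constant $C_2$. So if $C$ is large, Lemma \ref{lem:cups} gives a set of size $n^{C_1}$ on which $\gamma$ is expanding, or a set of size $C_1n$ on which $\gamma$ is contracting. After thinning, all new sequences are lacunary of the same kind as $\gamma$. In the first case a further polynomial loss finishes the proof.

In the second case the new profiles are decreasing, and we make the remaining comparisons homogeneous by a constant loss. Two new profiles agree pointwise up to a factor $E^2$, so thinning suffices for them. The values of a new profile are among the numbers $\Delta\xi(i,j)$, so its comparisons with remote profiles are already homogeneous. The other old profiles are increasing, so each can be separated from a new profile by keeping half of the set, as in Step 2. Now \eqref{eq:criterion} applies.
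\end{proof}

\section{The upper bound in dimension $d$}\label{sec:main}

We prove Theorems \ref{thm:fields} and \ref{thm:omin} together. Fix a formula $\varphi(x_1,\dots,x_k;z)$ as in either theorem. All constants in this section depend only on $\varphi$.

In the $o$-minimal case, let $f(x,z)$ list all the maps that occur in Definition \ref{def:split}. In the case of a field, put $f(x,z)=x$. We use quantifier elimination, due to Tarski for $\RR$ and to \cite{Mac,PR} for $p$-adic fields. It shows that there is $N\geq2$ such that the truth value of $\varphi$ is determined by finitely many data of the following two kinds.
\begin{enumerate}[(i)]
\item Whether a polynomial $P(f(x_1,z),\dots,f(x_k,z),z)$ vanishes and, if it does not, its class in $F^\times/(F^\times)^N$.
\item In the $o$-minimal case, the truth value of a formula $\psi(\phi(x_1,z),\dots,\phi(x_k,z);z)$, where $\phi$ is a coordinate of $f$.
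\end{enumerate}
Recall that $(F^\times)^N$ is open and has finite index in $F^\times$. Let $D\geq1$ bound the degrees in (i).

Fix a parameter $b$ and a sequence $(a_i)_{i\in I}$ in $F^d$. Let $V$ be the space of functions $i\mapsto G(f(a_i,b))$, where $G$ is a polynomial of degree at most $D$. Mark the functions $i\mapsto\phi(a_i,b)$ from (ii). Choose a constant $m$ bounding both $\dim V$ and the number of marked functions.

\subsection{Independent functions}

For $u=(u_1,\dots,u_e)\in V^e$ nowhere zero on $J$, and $\lambda\in\RR^e$, put
\[\ell_\lambda=\lambda_1\log|u_1|+\dots+\lambda_e\log|u_e|.\]
Given $S\subseteq\RR^e$, we say that $u$ is \emph{$S$-independent} on $J$ if it is nowhere zero and $\ell_\lambda$ is separated on $J$ for every nonzero $\lambda\in S$.

In the $o$-minimal case we need the Wilkie inequality, in the following form.

\begin{fact}[\cite{vdD97}]\label{fac:wilkie}
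Let $\CR$ be a polynomially bounded $o$-minimal expansion of the real field, with field of exponents $\Lambda$. Let $\CR\preceq\CM\preceq\CM'$, where $\CM'$ is the definable closure of $M$ and $d$ further elements. Let $v$ be the valuation on $M'$ whose ring is the convex hull of $\RR$. Then $v(M'^\times)/v(M^\times)$ has dimension at most $d$ over $\Lambda$.
\end{fact}

\begin{lem}\label{lem:dim}
There are a finite $S_{d+1}\subseteq\RR^{d+1}$ and $N_0\geq2$, depending only on $\varphi$, such that no $u\in V^{d+1}$ is $S_{d+1}$-independent on a set of size $N_0$.
\end{lem}
\begin{proof}
In the case of a field, the coordinates of $u$ are given by $d+1$ polynomials of degree at most $D$ in $d$ variables. For some $D'=D'(d,D)$ we have $\binom{D'+d+1}{d+1}>\binom{DD'+d}{d}$. So there is a nontrivial relation $\sum_\alpha c_\alpha u^\alpha=0$ of degree at most $D'$. Let $H$ be the number of exponents $\alpha$ of degree at most $D'$, and let $S_{d+1}$ be the set of their differences.

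At each index where $u$ is nowhere zero, the two largest terms of the relation are nonzero and agree in absolute value up to a factor $H$. For a given pair $\alpha\neq\alpha'$, this confines $\ell_{\alpha-\alpha'}$ to a fixed interval of length $2\log H$. A separated sequence meets that interval at most $2\log H+1$ times. So any $N_0>H^2(2\log H+1)$ works.

In the $o$-minimal case, all the tuples $u$ come from one definable family $u(x,c)$. Suppose that the lemma fails for every finite $S_{d+1}\subseteq\Lambda^{d+1}$ and every $N_0$. Write $|u|^\lambda=\prod_j|u_j|^{\lambda_j}$. By compactness, some elementary extension $\CM$ contains a parameter $c$ and points $a_1,a_2,\ldots\in M^d$ with the following property. For each nonzero $\lambda\in\Lambda^{d+1}$, the sequence $|u(a_i,c)|^\lambda$ is positive and monotone, and changes by a factor at least $2$ at each step.

For such $\lambda$, for $t\in M^{>0}$ and for $H\in\NN$, only finitely many $a_i$ satisfy the condition $t/H\leq|u(x,c)|^\lambda\leq Ht$. By compactness again, there is a point $a$ in a further extension at which no $u_j$ vanishes and none of these conditions holds. The $d+1$ values $v(u_j(a,c))$ are then $\Lambda$-linearly independent modulo $v(M^\times)$. This contradicts Fact \ref{fac:wilkie}.
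\end{proof}

For $e=d,d-1,\dots,0$, define finite subsets of $\RR^e$ by
\begin{align*}
U_e&=\{0\}\cup\{-\lambda/\nu:(\lambda,\nu)\in S_{e+1},\ \nu\in\RR\setminus\{0\}\},\\
S_e&=(U_e-U_e)\cup\{\lambda:(\lambda,0)\in S_{e+1}\}.
\end{align*}
If $u\in V^e$ is $S_e$-independent on a set, then after thinning, the functions $2^{\ell_\mu}$ with $\mu\in U_e$ satisfy the assumptions on weights in Section \ref{sec:weights}. The word ``prepared'' will refer to these weights.

\begin{lem}\label{lem:step}
There is a constant $C$ such that the following holds. Let $u\in V^e$ be $S_e$-independent on $I_0\subseteq I$.
\begin{enumerate}
\item Let $e<d$, $T\geq2$ and $|I_0|\geq2^{T^C}$. Then either $I_0$ has a prepared subset of size at least $2^T$, or there are $g\in V$ and $J\subseteq I_0$ with $|J|\geq T$ such that, on $J$, the tuple $(u,g)$ is $S_{e+1}$-independent and $\ell_\lambda$ is lacunary for every nonzero $\lambda\in S_e$.
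\item If $e=d$ and $|I_0|\geq C$, then $I_0$ has a prepared subset of size at least $|I_0|/C$.
\end{enumerate}
\end{lem}
\begin{proof}
First thin $I_0$ as above. For $(\lambda,\nu)\in S_{e+1}$ with $\nu\neq0$, the sequence attached to $(u,g)$ is
\[\ell_{(\lambda,\nu)}=\nu\log(|g|/w),\qquad\text{where }w=2^{\ell_\mu}\text{ and }\mu=-\lambda/\nu\in U_e .\]
Suppose that $g$ is free on some set. Apply the Erd\H{o}s--Szekeres theorem on monotone subsequences once for each weight, and then thin. This makes all these sequences separated. Those with $\nu=0$ are separated already. So there is a constant $C_1$ such that, for $T\geq2$, if $g$ is free on a set of size $T^{C_1}$, then $(u,g)$ is $S_{e+1}$-independent on a subset of size $T$.

(1) Put $T_1=T^{C_1}$ and $\Xi=\{\ell_\lambda:0\neq\lambda\in S_e\}$, and let $c\geq1$ be an integer as in Corollary \ref{cor:prepared}. By Lemma \ref{lem:shrink}, $\Xi$ has a $Q$-shrinking on a set $I'\subseteq I_0$ of size at least $Q^{T_1^{c+1}}$. If $(*)$ fails on $I'$ for chains of length $T_1$, we get the second alternative, because the members of $\Xi$ are lacunary on transversals. If $(*)$ holds, Corollary \ref{cor:prepared} gives a prepared set of size at least $Q^{T_1^{c+1}-T_1^c}\geq2^T$.

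(2) Take $\Xi=\emptyset$, $Q=2$ and $L^\circ=L$. By Lemma \ref{lem:dim}, condition $(*)$ holds for chains of the constant length $N_0^{C_1}$. Apply Corollary \ref{cor:prepared}.
\end{proof}

\subsection{Prepared sets}

Recall that $t_1,t_2,\dots$ is \emph{$h$-growing} if $t_1\geq h$ and $t_{i+1}\geq t_i^h$ for all $i$. The following is needed only for the data of kind (ii).

\begin{fact}[{\cite[Corollary 3.7]{CST}}]\label{fac:growing}
Fix finitely many formulas of dimension $1$ in a polynomially bounded $o$-minimal expansion of the real field. There are $h$ and $c>0$ such that, for any values of the parameters, every $h$-growing sequence of sufficiently large length $n$ has a subsequence of length at least $cn$ that is indiscernible for all these formulas.
\end{fact}

\begin{lem}\label{lem:finish}
There is a constant $C$ such that the following holds for large $n$. Let $u\in V^e$, with $e\leq d$, be $S_e$-independent on a prepared set $J$. Assume that
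\begin{enumerate}
\item $|J|\geq2^{n^C}$, or
\item $e=d$, $|J|\geq2^{C\theta_d(n)}$, and $\ell_{(\lambda,0)}$ is lacunary on $J$ for every nonzero $\lambda\in S_{d-1}$.
\end{enumerate}
Then $(a_i)_{i\in J}$ has a $\varphi(\cdot\,;b)$-indiscernible subsequence of length $n$.
\end{lem}
\begin{proof}
Let $f_1,\dots,f_r$ span $V$ on $J$ and have distinct weights $w_1,\dots,w_r$. By a constant loss, each $f_l$ has a constant class in $F^\times/(F^\times)^N$. On $J^k$, each polynomial in (i) can be written as
\[P=\sum_{\alpha\in\{1,\dots,r\}^k}c_\alpha f_{\alpha_1}(i_1)\cdots f_{\alpha_k}(i_k),\qquad c_\alpha\in F.\]
Take two nonzero terms, indexed by $\alpha\neq\alpha'$. The logarithm of the absolute value of their ratio differs by at most $2k$ from
\begin{equation}\label{eq:form}
c+\xi_1(i_1)+\dots+\xi_k(i_k),\qquad\text{where }\xi_j=\log(w_{\alpha_j}/w_{\alpha'_j})
\end{equation}
and $c$ does not depend on the indices. The $\xi_j$ are not all zero. The nonzero ones are separated and belong to $\Xi=\{\ell_\lambda:0\neq\lambda\in U_e-U_e\}$.

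We apply Proposition \ref{prop:linear} to the inequalities stating that the expressions \eqref{eq:form} are positive. In case (1) we use part (a). In case (2) put
\[\Gamma=\{\ell_{(\lambda/\nu,1)}:(\lambda,\nu)\in U_d-U_d,\ \nu\neq0\}.\]
Recall that $U_d-U_d\subseteq S_d$. If $\ell_{(\lambda,0)}\in\Xi$, then $\lambda\in S_{d-1}$, so this sequence is lacunary. Every other member of $\Xi$ is a multiple $\nu\gamma$ with $\gamma\in\Gamma$, and $\nu$ ranges over a fixed finite set. The difference of two distinct members of $\Gamma$ is $\ell_{(\lambda,0)}$ with $0\neq\lambda\in U_{d-1}-U_{d-1}\subseteq S_{d-1}$, so it is lacunary. Thus part (b) applies, and for $d=1$ part (c) applies. In all cases we get $J'\subseteq J$ of size $C'n$, for any prescribed constant $C'$, on which the inequalities are homogeneous and the members of $\Xi$ are lacunary.

Now $s$-thin $J'$. In a remaining tuple, we can move an index $i_j$ with $\xi_j\neq0$ by $s-1$ places either way in $J'$ without changing the truth of the inequality. So \eqref{eq:form} has absolute value at least $s-1$. Hence, for each $P$, either all $c_\alpha$ vanish, or one fixed term exceeds all the others by a factor $2^{s-1-2k}$ on every increasing tuple. If the constant $s$ is large enough, $P$ is the product of this term and an element of $(F^\times)^N$. Therefore the data (i) are constant on increasing tuples.

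It remains to treat a condition of kind (ii), with marked function $\phi$. If $\phi$ is constant on $J$, there is nothing to prove. Otherwise some $\phi-a$ has weight $2^{\ell_\mu}$ with $0\neq\mu\in U_e$. By a constant loss, $\phi-a$ has constant sign. The sequence $\ell_\mu\in\Xi$ is separated and lacunary, so its profile satisfies $\hat\ell_\mu\geq1$. We can thus write
\[\phi(i)=a+a't_i^{\,\varepsilon},\qquad\text{with }\varepsilon\in\{1,-1\}\text{ and }|\log t_i-\hat\ell_\mu(i)|\leq1 .\]
For any prescribed $h$, after thinning either $(t_i)$ or its reverse is $h$-growing. Apply Fact \ref{fac:growing} to the formulas $\psi(y+y't_1^{\,\varepsilon},\dots,y+y't_k^{\,\varepsilon};z)$, with the variables $t_j$ taken in both orders. This makes the condition homogeneous by a constant loss. There are boundedly many such conditions, so for large $C'$ at least $n$ indices remain.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:fields} and \ref{thm:omin}]
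Let $C$ be large enough for Lemmas \ref{lem:step} and \ref{lem:finish}, and let $n$ be large. Put
\[T_d=2^{2C\theta_d(n)},\qquad T_e=2^{T_{e+1}^C}\quad(0\leq e<d).\]
Then $T_0\leq\twr_{d+2}(C'\theta_d(n))$ for a constant $C'$. Suppose that $|I|\geq T_0$.

The empty tuple is $S_0$-independent on $I$. Apply Lemma \ref{lem:step}(1) for $e=0,1,\dots,d-1$ in turn, with $T=T_{e+1}$. If the first alternative occurs at some stage, we have a prepared set of size at least $2^{T_d}\geq2^{n^C}$, and Lemma \ref{lem:finish}(1) finishes the proof.

Otherwise we reach $u\in V^d$ which is $S_d$-independent on a set of size at least $T_d$, with $\ell_{(\lambda,0)}$ lacunary for all nonzero $\lambda\in S_{d-1}$. By Lemma \ref{lem:step}(2), this set has a prepared subset of size at least $T_d/C\geq2^{C\theta_d(n)}$. Now Lemma \ref{lem:finish}(2) applies.
\end{proof}

\section{Lower bound in the $p$-adics}\label{sec:lower}

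We adapt the construction of \cite{CFPSS,EMRS}. Order $\{0,1\}^H$ lexicographically, and let $\delta(\alpha,\alpha')$ be the first coordinate in which $\alpha$ and $\alpha'$ differ. Let $\chi$ be a $\{0,1\}$-coloring of the $k$-subsets of $\{1,\dots,H\}$, where $k\geq3$. For $\alpha_1<\dots<\alpha_{k+1}$, put $\delta_j=\delta(\alpha_j,\alpha_{j+1})$. The \emph{step-up} of $\chi$ gives this tuple the color $\chi(\{\delta_1,\dots,\delta_k\})$ if the $\delta_j$ are strictly monotone, the color $1$ if $\delta_1<\delta_2>\delta_3$, and the color $0$ otherwise.

\begin{fact}[Erd\H{o}s and Hajnal, see {\cite[Section 2]{EMRS}}]\label{fac:stepup}
If $\chi$ has no homogeneous set of size $n$, then its step-up has none of size $2n+k-4$.
\end{fact}

\begin{prop}
Let $F$ be a finite extension of $\QQ_p$ and let $d\geq1$. The field $F$ has a formula of dimension $d$ and arity $d+3$ with $R^*_\varphi(n)\geq\twr_{d+2}(cn)$ for some $c>0$ and all large $n$.
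\end{prop}
\begin{proof}
Call a formula \emph{robust} on a sequence if its truth value is constant near each increasing tuple from the sequence. Note that the relation $|x|\leq|y|$ is definable in $F$, and is locally constant where $xy\neq0$.

For $d=1$, let $H=2^n$, and color $i<j<l$ according to whether $i+l\geq2j$. A homogeneous set is lacunary, so it has fewer than $n+2$ elements. For $\alpha\in\{0,1\}^H$ put $a_\alpha=\sum_i\alpha(i)p^i$. Then $|a_\alpha-a_{\alpha'}|=|p|^{\delta(\alpha,\alpha')}$. So the step-up is expressed by comparing absolute values of products of differences. This gives a fixed formula of arity $4$ which is robust on a sequence of length $\twr_3(n)$. By Fact \ref{fac:stepup}, this sequence has no indiscernible subsequence of length $2n+3$.

Suppose that $\Phi$ has arity $k$ and is robust on $b_1,\dots,b_H\in F^d$. For a high power $\epsilon$ of $p$, put
\[a_\alpha=\sum_i\alpha(i)\epsilon^i(1,b_i)\in F^{d+1}.\]
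For points $(x,y),(x',y')\in F\times F^d$ with $x\neq x'$, call $(y-y')/(x-x')$ their \emph{slope}. The first coordinates of $a_\alpha$ and $a_{\alpha'}$ are at distance $|\epsilon|^{\delta(\alpha,\alpha')}$, so comparisons between the $\delta_j$ are definable. As $\epsilon\to0$, the slope of $a_\alpha$ and $a_{\alpha'}$ tends to $b_{\delta(\alpha,\alpha')}$.

Define a formula of arity $k+1$ by the rule for the step-up. In the monotone case it applies $\Phi$ to the $k$ consecutive slopes, listed in order of increasing $\delta_j$. This formula depends only on $\Phi$. For small $\epsilon$ it is robust on $(a_\alpha)$ and defines the step-up there. After $d-1$ such steps we have a sequence of length $\twr_{d+2}(n)$ in $F^d$ whose indiscernible subsequences have length $O_d(n)$.
\end{proof}

\section{Counterexample without archimedean models}\label{sec:counter}

Let $\RR^*$ be a proper elementary extension of $\RR_{\exp}$, and let $\omega\in\RR^*$ exceed every real number. Let $\CM$ be the ordered field $\RR^*$ expanded by the function that equals $\exp$ on $[-\omega,\omega]$ and is $0$ elsewhere. Since $\RR_{\exp}$ is $o$-minimal \cite{Wil}, so is $\CM$.

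\begin{lem}\label{lem:polybdd}
The structure $\CM$ is polynomially bounded.
\end{lem}
\begin{proof}
For real $t>0$, let $\RR_t$ be the real field with $\exp$ restricted in the same way to $[-t,t]$. It is definable in $\RR_{\mathrm{an}}$. So each unary function definable in $\RR_t$ is eventually zero, or is asymptotic to $cx^q$ with $c\neq0$ and $q\in\QQ$ \cite{vdD86}.

Fix a formula $\psi(x,y;z)$ in the language of $\CM$. The functions $g$ that it defines in the structures $\RR_t$, as $z$ and $t$ vary, form a family definable in $\RR_{\exp}$. Consider the limits $\lim_{x\to\infty}\log|g(x)|/\log x$, taken over the members that are not eventually zero. They form a subset of $\QQ$ which is definable in $\RR_{\exp}$, and hence finite. So there is $N$ such that every member satisfies $|g(x)|\leq x^N$ for all sufficiently large $x$. This is a first-order statement about $\RR_{\exp}$. It therefore holds in $\RR^*$, and in particular for $t=\omega$.
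\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
By \cite[Theorem 4.1]{CST}, for each $k\geq3$ there is a $k$-ary relation $E_k$ on $\RR$, definable in $\RR_{\exp}$, whose Ramsey function is at least $\twr_{k-1}(cn)$. By model completeness \cite{Wil}, $E_k$ has a definition of the form
\[\exists\bar y\ \ P(\bar x,\bar y,e^{\bar x},e^{\bar y})=0\]
with $P$ a real polynomial. Requiring $\bar x$ and $\bar y$ to lie in $[-\omega,\omega]$ gives a formula $\varphi_k$ of $\CM$.

A real tuple in $E_k$ has real witnesses, so it satisfies $\varphi_k$. Conversely, a real tuple satisfying $\varphi_k$ lies in $E_k$, because $\RR_{\exp}\preceq\RR^*$. So the real sequences that give the lower bound for $E_k$ give it for $\varphi_k$ as well. Together with Lemma \ref{lem:polybdd}, this proves the theorem.
\end{proof}

\end{document}
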